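\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\GL}{\on{GL}}
\newcommand{\hgt}{\on{ht}}
\newcommand{\vol}{\on{vol}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Nm}{\on{Nm}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sm}{\mathsf{m}}
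\newcommand{\sM}{\mathsf{M}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Invariant measures on conjugacy classes over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alekseev, Bursztyn and Meinrenken used pure spinors to construct
invariant measures on the conjugacy classes of a Lie group with a
bi-invariant pseudo-Riemannian metric. Over a local field of positive
characteristic such a metric is no longer sufficient. We prove that it
is also unnecessary: every conjugacy class of every reductive group
carries an invariant measure. We then show that this measure is finite
on compact subsets of the group, so that orbital integrals converge. We
prove this for all classes of a connected group in good characteristic,
and in any characteristic for all classes defined over a global field.
The proof is a counting argument on curves with many rational points.
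\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}\label{sec:intro}

Let $G$ be an algebraic group over a local field $F$. The conjugacy class
$\Co$ of an element $\gamma\in G(F)$ is a homogeneous space $G(F)/H$, where
$H$ is the centralizer of $\gamma$. In order to integrate over $\Co$ one
needs an invariant measure $\mu_\Co$. Since $\Co$ is usually not closed,
one also needs to know that
\[ \mu_\Co(\Co\cap\Omega)<\infty\quad
   \text{for all compact }\Omega\subset G(F). \]
If both conditions hold, we call $\Co$ a \emph{Radon class}. Equivalently,
the orbital integral $\int_\Co f\,d\mu_\Co$ is defined and converges
absolutely for all $f\in C_c(G(F))$.

Over the real and complex numbers, Alekseev, Bursztyn and Meinrenken
\cite[\S5.2]{ABM} obtained $\mu_\Co$ from a pairing of pure spinors, as the
Liouville measure of a quasi-Hamiltonian space. Their hypothesis is that
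the Lie algebra $\g$ has an invariant inner product, and their principal
examples are the semi-simple groups. In characteristic $p>0$ this
mechanism breaks down. A semi-simple group such as $\on{SL}_p$ may have no
invariant inner product. Centralizers need not be smooth, and a class in
$\on{Sp}_4(F)$ can have dimension $7$. Moreover, for every $p$ there are
groups with an invariant inner product having a class with no invariant
measure.

In this article we show that for reductive groups the conclusion
survives, with no assumption on inner products, on centralizers, or on
$p$. Let $F$ be a local field of characteristic $p>0$, and let $G$ be a
reductive group over $F$, not necessarily connected. We prove:
\begin{enumerate}
\item[(A)] \emph{Every conjugacy class in $G(F)$ carries an invariant
measure.} It comes from an invariant algebraic volume form on a finite
cover (Theorem \ref{th:volume}).
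\item[(B)] \emph{If $G$ and $\gamma$ are defined over a global field with
completion $F$, then the class of $\gamma$ is Radon}
(Theorem \ref{th:arith}).
\item[(C)] \emph{If $G$ is connected and $p$ is good for $G$, then every
conjugacy class in $G(F)$ is Radon} (Theorem \ref{th:good}).
\end{enumerate}
Recall that all primes are good in type $A$, odd primes are good in types
$B,C,D$, primes $p>3$ in types $G_2,F_4,E_6,E_7$, and primes $p>5$ in type
$E_8$. Statement (B) gives the convergence of all local orbital integrals of
rational elements of reductive groups over global function fields. One
case is left open: for $p$ bad or $G$ disconnected, we do not prove in
general that a class which cannot be defined over a global field is Radon.

In characteristic zero, the Radon property is the theorem of Deligne and
Ranga Rao \cite{RR}. In characteristic $p$, invariant measures were known
for smooth centralizers in the presence of an inner product
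\cite{SS,Mc}. McNinch \cite[\S8]{Mc} proved convergence for unipotent
classes under hypotheses which exclude the bad primes, and for all classes
if in addition $p-1$ exceeds the semi-simple rank. For arbitrary $p$, all
classes were treated by Deligne--Kazhdan--Vign\'eras \cite{DKV} for inner
forms of $\GL_n$, and recently by Kim--Park \cite{KP} for unitary groups.
Kim and Park expect their method to extend to the other classical groups
for $p\ne2$; that case is contained in (C). For general groups in bad
characteristic, the closest work known to us is by Lemaire \cite{Le}. He
proves convergence for unipotent classes that are open in their Hesselink
stratum, and for further unipotent classes under two hypotheses. The first
of these hypotheses is the unimodularity of the centralizer, which by (A)
always holds.

The proofs just mentioned attach a parabolic subgroup to $\gamma$ and
compute the measure. Our proof of (B) uses nothing about the structure
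of $\gamma$ or $H$. We choose a function field having $N$ places with
completion $F$, and genus $O(N)$; this is possible by a theorem of Serre
\cite{Se}. We then count $G$-bundles equipped with a rational automorphism,
as on the geometric side of the trace formula. For any partial sum $S$ of
the series defining $\mu_\Co(\Co\cap\Omega)$, the count gives
\[ S^N\le A^N(1+bN)^r, \]
where only $b$ depends on the partial sum. As in the familiar tensor power
trick, taking $N$-th roots removes $b$. Statements (A) and (C) are deduced
from (B).

Section \ref{sec:classes} reviews the case of an inner product, gives the
two examples mentioned above, and formulates a criterion for the Radon
property. Sections \ref{sec:heights} and \ref{sec:reduction} develop a
reduction theory with estimates that are uniform in the function field.
The count is carried out in Section \ref{sec:arith}. In Section
\ref{sec:volume} we obtain (A) by specialization, and in Section
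\ref{sec:good} we obtain (C) by descent to unipotent classes.

\vskip.15in\noindent{\bf Notation.}
Except in Section \ref{subsec:inner}, $F$ is a local field of
characteristic $p>0$, with ring of integers $\mathcal O_F$ and residue field
$\Fq\subset F$. A \emph{reductive} group is a smooth affine group whose
identity component is reductive; for such a group $G(F)$ is unimodular.
Conjugacy classes are orbits of $G(F)$, and the orbits over an algebraic
closure $\ol F$ are called \emph{geometric} classes. Smoothness of a
centralizer refers to the centralizer scheme. For an algebraic action over
$F$, the orbits on $F$-points are locally closed
\cite[\S6 and Appendix]{BZ}, hence homeomorphic to the corresponding coset
spaces. Invariant measures on coset spaces are understood to be non-zero
and finite on compact subsets of the coset space. We abbreviate
$\mu_\Co(\Co\cap\Omega)$ to $\mu_\Co(\Omega)$.

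{\small\tableofcontents}

\section{Conjugacy classes over local fields}\label{sec:classes}

\subsection{Invariant inner products}\label{subsec:inner}
An \emph{invariant inner product} on $\g$ is a non-degenerate
$\Ad$-invariant symmetric bilinear form. We begin with the classical
situation, see \cite{SS} and \cite[\S8]{Mc}.

\begin{proposition}\label{prop:inner}
Let $G$ be a smooth affine group over any local field, with an invariant
inner product $B$. If the centralizer of $\gamma$ is smooth, then the class
$\Co$ of $\gamma$ carries an invariant measure.
\end{proposition}
\begin{proof}
By smoothness, $T_\gamma\Co=\g/\ker(1-\Ad_\gamma)$. The bilinear form
$\beta(\xi,\xi')=B((1-\Ad_\gamma)\xi,\xi')$ has left and right radical
$\ker(1-\Ad_\gamma)$. It therefore defines a non-degenerate $H$-invariant
form on $T_\gamma\Co$, and $|\det\beta|^{1/2}$ is an $H$-invariant density.
\end{proof}

For $F=\R$ the smoothness is automatic, the skew-symmetric part of $\beta$
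is the 2-form $\omega_\Co$ of \cite[\S3.3]{ABM}, and the measure is
proportional to the Liouville measure.

\subsection{Two examples}
In characteristic $p$ the smoothness assumption cannot be dropped.

\begin{example}
Let $G=\GL_2\ltimes V$, where $V=F^2\oplus(F^2)^*$ and $g\in\GL_2$ acts
through the matrix $(g_{ij}^p)$. This representation has zero differential,
so $V$ acts trivially on $\g=\mathfrak{gl}_2\oplus V$. The trace form on
$\mathfrak{gl}_2$ and the duality pairing on $V$ thus define an invariant
inner product. In particular $G(F)$ is unimodular. The centralizer of
$(e_1,0)\in V$ is $P\ltimes V$, where $P\subset\GL_2(F)$ is the stabilizer of
$e_1$. The group $P$ is not unimodular, and it acts on $V$ with determinant
$1$. Hence this class has no invariant measure.
\end{example}

For reductive groups, the parity statement of \cite[\S5.2]{ABM} fails as
well.

\begin{example}\label{ex:sp4}
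Let $p=2$, let $t$ be a uniformizer, and take
\[ \gamma=\begin{pmatrix}1&S\\0&1\end{pmatrix}\in\on{Sp}_4(F),\qquad
   S=\begin{pmatrix}1&0\\0&t\end{pmatrix}. \]
An element of $H$ preserves $\ker(\gamma-1)$, so it is block triangular,
and its upper left block $a$ satisfies $aSa^\top=S$. The diagonal entries of
this equation read $a_{11}^2+ta_{12}^2=1$ and $a_{21}^2+ta_{22}^2=t$, which
force $a=1$. Thus $H\cong F^3$, and the analytic manifold $G(F)/H$ has
dimension $7$ although $\det\Ad_\gamma=1$. Theorem \ref{th:arith} will show
that this class is Radon.
\end{example}

\subsection{A criterion}
Let $G$ be reductive, and let $U\subset G(F)$ be a compact open subgroup.
Let $\vol$ be the left Haar measure on the centralizer $H\subset G(F)$ of
$\gamma$ with $\vol(H\cap U)=1$, and put
\[ \sm(g)=\vol(H\cap gUg^{-1})^{-1},\qquad g\in G(F). \]

\begin{lemma}\label{lem:criterion}
Suppose that for each compact $\Omega\subset G(F)$ there is a constant $A$
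such that
\[ \sm(g_1)+\cdots+\sm(g_k)\le A \]
whenever the double cosets $Hg_iU$ are distinct and
$g_i^{-1}\gamma g_i\in\Omega$ for all $i$. Then $H$ is unimodular, and the
class of $\gamma$ is Radon.
\end{lemma}
\begin{proof}
Take $\Omega=\{\gamma\}$ and $k=1$. It follows that $\sm|_H$ is bounded.
Up to inversion this function is the modular character of $H$, which is
therefore trivial. Hence $H\backslash G(F)$ has an invariant measure.
Suitably normalized, it gives the set $H\backslash HgU$ the mass $\sm(g)$.
These sets form a countable partition, and summing over those which meet
$\{Hg\,|\,g^{-1}\gamma g\in\Omega\}$ we obtain $\mu_\Co(\Omega)\le A$.
\end{proof}

\section{Heights on function fields}\label{sec:heights}
In this Section we choose the fields over which the count takes place,
and collect some elementary estimates.

\subsection{Global subfields}
A \emph{global subfield} of $F$ is a finite extension $K\subset F$ of
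$\Fq(t)$, for some uniformizer $t$ of $F$. It is dense in $F$. Since $t$ is
a $p$-basis of both $\Fq(t)$ and $F$, the extension $K/\Fq(t)$ is separable.
Thus $t$ is a $p$-basis of $K$, and $F/K$ is separable as well. If $F$ is a
completion of a global field $K_0$, then $K_0\Fq$ is a global subfield. We
write $K^h$ for the algebraic closure of $K$ in $F$; it is a directed union
of global subfields. Part (b) of the next lemma is a form of Greenberg's
approximation theorem \cite{Gr}.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item[(a)] Every $a\in F$ lies in some global subfield.
\item[(b)] If $V$ is an affine scheme of finite type over a global subfield
$K$, then $V(K^h)$ is dense in $V(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We may assume $a\notin\Fq$. After extracting $p$-th roots, and then
inverting or subtracting a constant, we may assume $a\notin F^p$ and $|a|<1$.
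Then $F$ is finite and separable over $\Fq((a))$. By Krasner's lemma it is
generated by an element $b$ algebraic over $\Fq(a)$. The field $\Fq(a,b)$ is
dense in $F$, so it contains a uniformizer and is a global subfield.

(b) Given a point of $V(F)$, replace $V$ by the reduced closure of its
image. Since $F/K$ is separable, there is a map from $V$ to an affine space,
defined over $K$ and \'etale at this point. On $F$-points it is a local
homeomorphism, and the nearby points lying over $K$-rational points belong
to $V(K^h)$.
\end{proof}

\subsection{Extensions with many rational places}
Fix a global subfield $K\supset\Fq(t)$. We denote the genus of a function
field $L$ by $\mathsf g_L$.

\begin{proposition}\label{prop:fields}
There are a constant $c_0$ and a sequence of pairs $(L,\Sigma)$ with the
following properties. Each $L$ is a finite extension of $K$, and $\Sigma$ is
a set of $N$ places of $L$, each equipped with a continuous $K$-isomorphism
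$L_w\cong F$. Furthermore $N\to\infty$, and
\[ [L:K]\le c_0N,\qquad \mathsf g_L\le c_0N. \]
\end{proposition}
\begin{proof}
By Serre's theorem \cite{Se}, there are function fields $L_0$ over $\Fq$
having distinct rational places $P_0,\ldots,P_n$, with $n$ arbitrarily large
and $\mathsf g_{L_0}/n$ bounded. Put $d=2n+2\mathsf g_{L_0}$. By
Riemann--Roch there is $z\in L_0$ with simple zeroes at $P_1,\ldots,P_n$ and
polar divisor at most $dP_0$. Identify $z$ with $t$. Then
$[L_0:\Fq(t)]\le d$, and expansion at $P_i$ gives an $\Fq(t)$-embedding
$L_0\to\Fq((t))=F$ for each $i\ge1$.

Let $e=[K:\Fq(t)]$. The algebra $K\otimes_{\Fq(t)}L_0$ is a product of at
most $e$ fields, and our $n$ embeddings extend to $K$-homomorphisms from this
algebra to $F$. At least $n/e$ of them factor through the same field $L$.
They define distinct places of $L$, which form the set $\Sigma$. We have
$L=KL_0$, with $[L:K]\le d$ and $[L:L_0]\le e$. Castelnuovo's inequality
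\cite[Theorem 3.11.3]{St} gives
$\mathsf g_L\le d\,\mathsf g_K+e\,\mathsf g_{L_0}+(d-1)(e-1)$.
\end{proof}

We fix such a sequence until the end of Section \ref{sec:arith}. Note that
the constant field of each $L$ is $\Fq$. The symbol $O(N)$ stands for a
quantity bounded by a constant times $N$. The constant may depend on $K$, on
$c_0$, and on data fixed in advance, such as a group or a morphism over $K$.
\emph{It never depends on $(L,\Sigma)$, or on the adelic points being
considered.}

\subsection{Heights}
Let $\A$ be the ring of adeles of $L$, and $\OO\subset\A$ the ring of
integral adeles. For $y=(y_1,\ldots,y_n)\in\A^n$ define the polar divisor
and the \emph{height} by
\[ D(y)=\sum_w\max(0,-\on{ord}_wy_1,\ldots,-\on{ord}_wy_n)\,w,\qquad
   \hgt(y)=\deg D(y). \]
For $x\in\GL_r(\A)$, we define $D(x)$ and $\hgt(x)$ using the entries of both
$x$ and $x^{-1}$. Then $\hgt(xx')\le\hgt(x)+\hgt(x')$, and the height is
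bi-invariant under $\GL_r(\OO)$. A fixed vector with entries in $K$ has height
proportional to $[L:K]$. Hence, for a fixed polynomial map $f$ with
coefficients in $K$,
\begin{equation}\label{eq:poly}
 \hgt(f(y))\le\deg(f)\hgt(y)+O(N).
\end{equation}

\begin{lemma}\label{lem:count}
For fixed $c,n,r$, each of the sets
\[ \{y\in L^n\,|\,\hgt(y)\le cN\},\qquad
   \{x\in\GL_r(\A)\,|\,\hgt(x)\le cN\}/\GL_r(\OO) \]
has at most $q^{O(N)}$ elements.
\end{lemma}
\begin{proof}
Comparing Euler products, we have $\zeta_L(2)\le\zeta_K(2)^{[L:K]}$. The
number of effective divisors $D$ of degree at most $cN$ is therefore at most
$q^{2cN}\zeta_L(2)=q^{O(N)}$. For given $D$, there are at most
$q^{n(\deg D+1)}$ vectors $y\in L^n$ with $D(y)=D$. If $D(x)=D$, then
\begin{equation}\label{eq:sandwich}
 \OO(-D)^r\subset x\OO^r\subset\OO(D)^r.
\end{equation}
The coset of $x$ is determined by $x\OO^r$, and hence by the images of the
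$r$ columns of $x$ in $\OO(D)^r/\OO(-D)^r$. This leaves at most
$q^{2r^2\deg D}$ possibilities.
\end{proof}

\section{Reduction theory}\label{sec:reduction}
Reduction theory over a fixed function field goes back to Harder \cite{Ha}.
We need a version whose constants are controlled as $L$ varies. We follow
the strategy of Borel--Harish-Chandra \cite{BHC} and Borel \cite{Bo1}, which
passes from $\GL_r$ to a reductive subgroup by means of a closed orbit.

\subsection{The general linear group}
Choose a place $w_0\in\Sigma$, and let $t_0$ be the idele equal to $t$ at
$w_0$ and to $1$ elsewhere. For $\lambda\in\Z^r$ put
\[ a_\lambda=\on{diag}(t_0^{-\lambda_1},\ldots,t_0^{-\lambda_r}). \]
Its height is $\|\lambda\|=\max|\lambda_i|$. The following is the classical
function field analogue of Minkowski's second theorem.

\begin{lemma}\label{lem:minkowski}
Every $x\in\GL_r(\A)$ can be written $x=\xi a_\lambda b$, with
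$\xi\in\GL_r(L)$ and
\[ \hgt(b)\le r\,\mathsf g_L,\qquad
   \|\lambda\|\le 2r\hgt(x)+r\,\mathsf g_L. \]
\end{lemma}
\begin{proof}
View $\mathcal V=x\OO^r$ as a vector bundle with generic fiber $L^r$. Let
$V_n=L^r\cap t_0^n\mathcal V$ be the space of sections of
$\mathcal V(-nw_0)$, and let $\rho_n$ be the dimension of its $L$-span. Then
$\rho_n$ decreases from $r$ to $0$ as $n$ runs through $\Z$. Put
$\lambda_i=\max\{n\,|\,\rho_n\ge i\}$, choose $L$-independent vectors
$e_i\in V_{\lambda_i}$, and let $\xi$ be the matrix with columns $e_i$. Then
$\xi a_\lambda\OO^r\subset\mathcal V$. That is,
$b^{-1}=x^{-1}\xi a_\lambda$ has entries in $\OO$. The divisor of its
determinant has degree $\deg\mathcal V-\sum\lambda_i$.

The quotient $V_n/V_{n+1}$ embeds in the fiber at $w_0$ of a subbundle of
rank $\rho_n$, so its dimension over $\Fq$ is at most $\rho_n$. Summing these
inequalities and using Riemann--Roch, we find for $n\le\lambda_r$ that
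\[ \deg\mathcal V-rn+r(1-\mathsf g_L)\le\dim V_n\le\sum_i(\lambda_i-n+1). \]
Thus $\deg\mathcal V-\sum\lambda_i\le r\,\mathsf g_L$, and Cramer's rule
gives the bound on $\hgt(b)$. By \eqref{eq:sandwich} we have
$\lambda_i\le\hgt(x)$ and $\deg\mathcal V\ge-r\hgt(x)$. Together with the
preceding inequality, this gives the bound on $\|\lambda\|$.
\end{proof}

\subsection{Equivariant sections}
Let $G\subset\GL_r$ be a closed reductive subgroup over $K$. The quotient
$Y=\GL_r/G$ is affine \cite{Ri}. Choose an equivariant closed embedding
$Y\subset W$ into a representation of $\GL_r$ over $K$, and let $o\in Y(K)$
be the base point. We use coordinates on $W$ given by a basis of weight
vectors for the diagonal torus $T$.

For a cocharacter $\nu\in\Z^r$ of $T$, let $W_\nu^+$ (resp.\ $W^0_\nu$) be the
sum of the weight spaces $W_\chi$ with $\langle\chi,\nu\rangle\ge0$
(resp.\ $=0$). Let $Y_\nu^+=Y\cap W_\nu^+$ be the scheme-theoretic
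intersection. The projection $W_\nu^+\to W_\nu^0$ is the limit of the action
of $\nu(s)$ as $s\to0$. Since $Y$ is closed, it restricts to a
$T$-equivariant morphism $\pi_\nu\colon Y_\nu^+\to Y$. The next lemma is a
graded form of Hensel's lemma.

\begin{lemma}\label{lem:section}
There is a $K$-morphism $\sigma_\nu\colon Y_\nu^+\to\GL_r$ such that
\[ \sigma_\nu(y)\,\pi_\nu(y)=y,\qquad
   \sigma_\nu(ay)=a\,\sigma_\nu(y)\,a^{-1}\quad(a\in T). \]
\end{lemma}
\begin{proof}
Let $P=\{(g,y)\in\GL_r\times Y_\nu^+\,|\,g\,\pi_\nu(y)=y\}$, with $a\in T$
acting by $(g,y)\mapsto(aga^{-1},ay)$. We need an equivariant section of
$P\to Y_\nu^+$. This morphism is a base change of
$\GL_r\times Y\to Y\times Y,\ (g,y)\mapsto(gy,y)$, and hence is smooth because
$G$ is smooth.

The cocharacter $\nu$ defines gradings on $K[P]$ and on $R=K[Y_\nu^+]$, with
$R=\bigoplus_{j\ge0}R_j$. Let $I_j=R_{\ge j}$. Over
$\Spec(R/I_1)=Y\cap W_\nu^0$ we have the equivariant section $y\mapsto(1,y)$.
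Suppose we have extended it to an equivariant $R$-algebra homomorphism
$\phi_j\colon K[P]\to R/I_j$. By smoothness, $\phi_j$ lifts to an $R$-algebra
homomorphism $\phi\colon K[P]\to R/I_{j+1}$. For a $T$-weight vector $f$, let
$\phi_{j+1}(f)$ be the component of $\phi(f)$ having the same weight as $f$.
The other components lie in the square-zero ideal $I_j/I_{j+1}$. It follows
that $\phi_{j+1}$ is again an $R$-algebra homomorphism lifting $\phi_j$, and
it is equivariant.

If $f$ has degree $d$, then $\phi_j(f)\in(R/I_j)_d=R_d$ is independent of $j$
for $j>d$. These values define an equivariant $R$-algebra homomorphism
$K[P]\to R$.
\end{proof}

The pair $(Y_\nu^+,\pi_\nu)$ depends only on the signs of
$\langle\chi,\nu\rangle$ for the weights $\chi$ of $W$. We choose $\sigma_\nu$
to depend only on these signs. Then only finitely many morphisms occur, and
\eqref{eq:poly} applies to them uniformly.

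\subsection{Reductive groups}

\begin{proposition}\label{prop:reduction}
Every $x\in G(\A)$ can be written $x=\eta\,a_\nu b$, with $\eta\in\GL_r(L)$,
$b\in\GL_r(\A)$, and
\[ \hgt(\eta^{-1}o)=O(N),\qquad \hgt(b)=O(N),\qquad
   \|\nu\|\le2r\hgt(x)+O(N). \]
\end{proposition}
\begin{proof}
Write $x=\xi a_\lambda b_1$ as in Lemma \ref{lem:minkowski}, and put
$y=\xi^{-1}o\in Y(L)$. Since $xo=o$, we have $a_\lambda^{-1}y=b_1o$, which has
height $O(N)$. Let $\Psi$ be the set of weights occurring in $y$. If $y_j\ne0$
is a coordinate belonging to the weight $\chi$, the corresponding coordinate
of $a_\lambda^{-1}y$ is $t_0^{\langle\chi,\lambda\rangle}y_j$. Its divisor has
degree $\langle\chi,\lambda\rangle$, by the product formula. Hence
\[ \langle\chi,\lambda\rangle\ge-\hgt(b_1o),\qquad\chi\in\Psi. \]

Consider the cone
$\{\nu\in\R^r\,|\,\langle\chi,\nu\rangle\ge0\text{ for all }\chi\in\Psi\}$.
By Hoffman's inequality \cite{Ho}, the distance from a point to this cone is
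at most a constant times the largest violation of the defining inequalities.
Since the cone is generated by finitely many integral vectors, each of its
points is within bounded distance of one of its integral points. There are
only finitely many possible sets $\Psi$. We thus find $\nu\in\Z^r$ with
\[ \|\lambda-\nu\|=O(N),\qquad y\in Y_\nu^+(L). \]

Now $x=\xi a_\nu b_2$, where $b_2=a_{\lambda-\nu}b_1$ has height $O(N)$. The
point $y'=a_\nu^{-1}y=b_2o\in Y_\nu^+(\A)$ also has height $O(N)$. Put
$\eta=\xi\,\sigma_\nu(y)$. Since $a_\nu$ acts trivially on $W_\nu^0$, the
vector
\[ \eta^{-1}o=\sigma_\nu(y)^{-1}y=\pi_\nu(y)=\pi_\nu(y') \]
has height $O(N)$. By equivariance
$\sigma_\nu(y)=a_\nu\sigma_\nu(y')a_\nu^{-1}$, so that $x=\eta\,a_\nu b$ with
$b=\sigma_\nu(y')^{-1}b_2$. By \eqref{eq:poly}, $\hgt(b)=O(N)$.
\end{proof}

Let $\bU=G(\A)\cap\GL_r(\OO)$, a compact open subgroup of $G(\A)$.

\begin{theorem}[Uniform reduction]\label{th:reduction}
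For all $d\ge0$, the set $\{x\in G(\A)\,|\,\hgt(x)\le d\}$ meets at most
$q^{O(N)}(1+d)^r$ double cosets in $G(L)\backslash G(\A)/\bU$. The implied
constant is independent of $d$.
\end{theorem}
\begin{proof}
For each such $x$ choose a decomposition as in Proposition
\ref{prop:reduction}, and record the triple
$(\eta^{-1}o,\ \nu,\ b\GL_r(\OO))$. By Lemma \ref{lem:count} there are
at most $q^{O(N)}(1+d)^r$ triples. Suppose $x$ and $x'=\eta'a_\nu b'$ have the
same triple. Then $\eta'\eta^{-1}$ fixes $o$, so it lies in $G(L)$. Moreover
$x'=\eta'\eta^{-1}xk$ with $k=b^{-1}b'\in\GL_r(\OO)$. This equation shows that
$k\in G(\A)$, hence $k\in\bU$.
\end{proof}

\section{Arithmetic conjugacy classes}\label{sec:arith}

\begin{definition}
A conjugacy class in $G(F)$ is \emph{arithmetic} if there are a global
subfield $K$ and a model of $G$ over $K$ such that the class meets $G(K)$.
\end{definition}

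Throughout this Section, $G\subset\GL_r$ is reductive over $K$, and
$\gamma\in G(K)$. We will verify the criterion of Lemma \ref{lem:criterion}
for $U=G(F)\cap\GL_r(\mathcal O_F)$.

\subsection{A weighted count}
Fix a compact set $\Omega\subset G(F)$. There is a constant $c$, independent
of $(L,\Sigma)$, with the following property: any element of $G(\A)$ whose
components lie in $\Omega$ at the places of $\Sigma$, and equal $\gamma$ at all
other places, has height at most $cN$.

Let $\bH$ be the centralizer of $\gamma$ in $G(\A)$, and let
$\Lambda=\bH\cap G(L)$, a discrete subgroup. For $x\in G(\A)$ we have finite
groups
\[ \Gamma_x=G(L)\cap x\bU x^{-1},\qquad \Lambda_x=\Lambda\cap\Gamma_x. \]
Both $|\Lambda_x|$ and $\hgt(x^{-1}\gamma x)$ depend only on the double coset
$\Lambda x\bU$. Let $X_d$ be the set of double cosets $\Lambda x\bU$ having a
representative with
\[ \hgt(x)\le d,\qquad \hgt(x^{-1}\gamma x)\le cN, \]
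and put
\[ \sM(d)=\sum_{\Lambda x\bU\in X_d}\frac1{|\Lambda_x|}. \]

\begin{proposition}\label{prop:upper}
We have $\sM(d)\le q^{O(N)}(1+d)^r$, with implied constant independent of $d$.
\end{proposition}
\begin{proof}
By Theorem \ref{th:reduction}, it suffices to show that the elements of $X_d$
contained in one double coset $G(L)x_0\bU$ contribute at most $q^{O(N)}$. Let
\[ \Theta=\{\theta\in G(L)\,|\,\hgt(x_0^{-1}\theta x_0)\le cN\}. \]
The non-empty fibers of the map $\theta\mapsto x_0^{-1}\theta x_0\GL_r(\OO)$
on $\Theta$ are cosets of $\Gamma_{x_0}$. By Lemma \ref{lem:count},
$|\Theta|\le q^{O(N)}|\Gamma_{x_0}|$.

The double cosets $\Lambda x\bU$ contained in $G(L)x_0\bU$ are parametrized by
$\xi\in\Lambda\backslash G(L)/\Gamma_{x_0}$, where $x=\xi x_0$. The map
$\xi\mapsto\xi^{-1}\gamma\xi$ takes those belonging to $X_d$ to distinct orbits
for the conjugation action of $\Gamma_{x_0}$ on $\Theta$. The stabilizer of
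$\xi^{-1}\gamma\xi$ is $\xi^{-1}\Lambda_x\xi$, so its orbit has
$|\Gamma_{x_0}|/|\Lambda_x|$ elements. The contribution is therefore at most
$|\Theta|/|\Gamma_{x_0}|$.
\end{proof}

\subsection{Comparison with the local sum}
Let $g_1,\ldots,g_k\in G(F)$ lie in distinct double cosets $Hg_iU$, with
$g_i^{-1}\gamma g_i\in\Omega$. Choose an integer $b\ge0$ such that all matrices
$t^bg_i^{\pm1}$ have entries in $\mathcal O_F$.

\begin{proposition}\label{prop:lower}
We have $\big(\sum_i\sm(g_i)\big)^N\le q^{r^2}\,\sM(bN)$.
\end{proposition}
\begin{proof}
For $\bi=(i_w)\in\{1,\ldots,k\}^\Sigma$, let $g_\bi\in G(\A)$ have component
$g_{i_w}$ at $w\in\Sigma$, and component $1$ elsewhere. Put
\[ \bH_0=\bH\cap\bU,\qquad \bH_\bi=\bH\cap g_\bi\bU g_\bi^{-1}. \]
For $h\in\bH_0$, the element $x=hg_\bi$ has height at most $bN$, and
$x^{-1}\gamma x=g_\bi^{-1}\gamma g_\bi$ has height at most $cN$. Hence it
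represents an element of $X_{bN}$. If $hg_\bi$ and $h'g_{\bi'}$ represent the
same element, then their components at $\Sigma$ show that $\bi=\bi'$, and it
follows that $\Lambda h\bH_\bi=\Lambda h'\bH_\bi$.

Give $\bH$ the left Haar measure with $\vol(\bH_0)=1$. Since $\bH$ is the
product of $N$ copies of $H$ with a factor for the remaining places,
\[ \vol(\bH_\bi)^{-1}=\prod_{w\in\Sigma}\sm(g_{i_w}). \]
By left invariance the measure descends to $\Lambda\backslash\bH$; no
unimodularity is needed here. The image of $h\bH_\bi$ in this quotient has
measure $\vol(\bH_\bi)/|\Lambda_{hg_\bi}|$. The image of $\bH_0$ has measure
$1/|\Lambda\cap\bH_0|\ge q^{-r^2}$, because
$\Lambda\cap\bH_0\subset\GL_r(\Fq)$. Let $h\in\bH_0$ run through
representatives of the double cosets $\Lambda h\bH_\bi$ that meet $\bH_0$.
These double cosets cover $\bH_0$, and so
\[ \sum_h\frac1{|\Lambda_{hg_\bi}|}\ge q^{-r^2}\prod_{w\in\Sigma}\sm(g_{i_w}). \]
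Summing over $\bi$ gives the result.
\end{proof}

\begin{theorem}[Arithmetic classes]\label{th:arith}
Let $G$ be a reductive group over $F$. Every arithmetic conjugacy class in
$G(F)$ has unimodular centralizers and is Radon.
\end{theorem}
\begin{proof}
Propositions \ref{prop:upper} and \ref{prop:lower} give
\[ \Big(\sum_i\sm(g_i)\Big)^N\le A^N(1+bN)^r, \]
where $A$ is independent of $(L,\Sigma)$ and of $g_1,\ldots,g_k$. Keep the
$g_i$ fixed, take $N$-th roots, and let $N\to\infty$. We obtain
$\sum_i\sm(g_i)\le A$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\section{Volume forms on arbitrary conjugacy classes}\label{sec:volume}
We now let $G$ be any reductive group over $F$, and $\gamma$ any element of
$G(F)$. Unimodularity will follow by specializing to an arithmetic class.
The point requiring care is that the group of $F$-points of a non-smooth
centralizer could become larger under specialization.

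\subsection{The smooth part of the centralizer}\label{subsec:smooth}
Let $Z\subset G$ be the centralizer scheme of $\gamma$. It has a largest
smooth subgroup $\sH$ \cite[Lemma C.4.1]{CGP}, for which we need the following
explicit construction. Fix a uniformizer $t$, and let $J_0\subset F[G]$ be the
ideal of $Z$. If there is a relation
\begin{equation}\label{eq:relation}
 f_0^p+tf_1^p+\cdots+t^{p-1}f_{p-1}^p\in J_n,\qquad f_i\in F[G],
\end{equation}
in which some $f_i\notin J_n$, put $J_{n+1}=J_n+(f_0,\ldots,f_{p-1})$. The
process stops after finitely many steps, at an ideal $J$. Let
$\sH=\Spec(F[G]/J)$.

If $F'/F$ is separable algebraic, then $1,t,\ldots,t^{p-1}$ are linearly
independent over $(F')^p$. Hence the steps do not change the set of
$F'$-points, and $\sH(F')=Z(F')$. The expression in \eqref{eq:relation} is the
$p$-th power of $\sum f_i\otimes t^{i/p}$. Since the process has stopped,
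$F[\sH]\otimes_FF^{1/p}$ is reduced, and so $\sH$ is geometrically reduced. Its
points over the separable closure are therefore dense. They form a group, so
$\sH$ is a smooth subgroup of $G$.

In particular $H=\sH(F)$. The class $\Co=G(F)/H$ is open in $(G/\sH)(F)$, and
up to inversion the modular character of $H$ is
$h\mapsto|\det(\Ad_h|_{\on{Lie}\sH})|$.

\subsection{Specialization}

\begin{theorem}[Volume forms]\label{th:volume}
Let $G$ be a reductive group over $F$. The centralizer in $G(F)$ of any element
$\gamma$ is unimodular, so the class of $\gamma$ carries an invariant measure.
Moreover, the finite \'etale cover $G/\sH^0$ of $G/\sH$ carries a $G$-invariant
algebraic volume form defined over $F$.
\end{theorem}
\begin{proof}
Fix $h\in H$, and let $K=\Fq(t)$. The field $F$ is the directed union of its
finitely generated $K$-subalgebras $R$. For $R$ large enough the following
hold (see \cite[\S3.1]{Co} for the spreading out of reductive groups):
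\begin{enumerate}
\item[(i)] $G$ extends to a smooth affine $R$-group $\mathcal G$ with reductive
fibers, and $\gamma\in\mathcal G(R)$.
\item[(ii)] The finitely many functions used in Section \ref{subsec:smooth} lie
in $R[\mathcal G]$. The relations \eqref{eq:relation} hold for the corresponding
ideals of $R[\mathcal G]$, starting from the ideal of the centralizer of
$\gamma$.
\item[(iii)] The last of these ideals defines a smooth $R$-subgroup
$\mathcal H$, and $h\in\mathcal H(R)$.
\end{enumerate}
Then $\Delta=\det(\Ad_h|_{\on{Lie}\mathcal H})$ is a unit of $R$.

Let $s\colon R\to F$ be any $K$-homomorphism, and denote base change along $s$
by a subscript. Since $s(t)=t$, the relations \eqref{eq:relation} keep their
form. By the same linear independence as before, $\mathcal H_s(F)$ is the full
centralizer of $\gamma_s$ in $\mathcal G_s(F)$. By Lemma \ref{lem:approx}(b), we
can choose $s$ with values in a global subfield, and so close to the inclusion
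that $|s(\Delta)|=|\Delta|$. The class of $\gamma_s$ is then arithmetic.
Theorem \ref{th:arith} shows that $\mathcal H_s(F)$ is unimodular, hence
$|\Delta|=|s(\Delta)|=1$. Thus $H$ is unimodular.

Let $\chi$ be the character by which $\sH$ acts on $\det(\g/\on{Lie}\sH)$.
Choose a finite separable extension $F'/F$ over which $\sH^0$ has a split
maximal torus. The first part, applied over $F'$, shows that $|\chi|=1$ on
$\sH(F')=Z(F')$. Hence $\chi$ is trivial on the maximal torus, and therefore on
$\sH^0$. Any generator of $\det(\g/\on{Lie}\sH)^*$ thus extends to an invariant
volume form on $G/\sH^0$.
\end{proof}

\begin{remark}
In characteristic zero, Proposition \ref{prop:inner} applies to every element of
a connected reductive group. For such groups we conclude that \emph{every
conjugacy class, over every local field, carries an invariant measure}. Unlike
the Liouville measure of \cite{ABM}, the measure of Theorem \ref{th:volume} is
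only specified up to a scalar.
\end{remark}

\section{Good characteristic}\label{sec:good}
In this Section $G$ is connected. A general class is not arithmetic, since it
may have algebraically independent eigenvalues. We first remove the semi-simple
part, and then show that in good characteristic the remaining unipotent classes
are arithmetic.

\subsection{Descent to unipotent classes}
The Jordan decomposition $\gamma=\gamma_s\gamma_u$ need not be defined over $F$.
However, for a large power $Q$ of $p$ the element $\delta=\gamma^Q=\gamma_s^Q$ is
semi-simple and $F$-rational. Its centralizer is smooth, and the identity
component $M$ is a reductive $F$-group. A root takes the value $1$ on $\delta$ if
and only if it does so on $\gamma_s$. Hence $M_{\ol F}$ is the connected
centralizer of $\gamma_s$, and contains $\gamma$ \cite[11.12]{Bo2}. Let $\ol M$ be
the adjoint group of $M$. The image $u\in\ol M(F)$ of $\gamma$ is unipotent. The
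following adapts the descent used in \cite{RR}. All invariant measures appearing
in the proof exist by Theorem \ref{th:volume}.

\begin{proposition}\label{prop:descent}
If the class of $u$ in $\ol M(F)$ is Radon, then so is the class of $\gamma$ in
$G(F)$.
\end{proposition}
\begin{proof}
We first show that the class $\Co_M$ of $\gamma$ in $M(F)$ is Radon. Let
$\ol H\subset\ol M(F)$ be the centralizer of $u$, and $H_M=H\cap M(F)$. If
$g\in M(F)$ maps to $\ol H$, then $g\gamma g^{-1}=z\gamma$ with $z$ central in
$M$. Taking $Q$-th powers gives $z^Q=1$, and so $z=1$ because $z$ is semi-simple.
Thus $\Co_M$ maps bijectively onto the $M(F)$-orbit $\Co'$ of $u$.

Let $P=\{g\in\ol M(F)\,|\,gug^{-1}\in\Co'\}$. This is the product of the image
of $M(F)$ with $\ol H$. The image of $M(F)$ contains all commutators, since the
commutator morphism of $M$ factors through $\ol M\times\ol M$. Hence $P$ is a
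normal subgroup. It is locally closed because $\Co'$ is, so it is closed, and
therefore unimodular. The invariant measure $\mu'$ on
$\Co'=P/\ol H\cong M(F)/H_M$ corresponds to $\mu_{\Co_M}$. Integrating in stages,
the measure on the class of $u$ is given by
\[ \Omega\mapsto\int_{\ol M(F)/P}\mu'(g^{-1}\Omega g)\,dg. \]
Suppose $\Omega\subset\ol M(F)$ is compact, and invariant under conjugation by a
compact open subgroup. The integral is finite, and the integrand equals
$\mu'(\Omega)$ on a non-empty open set. Hence $\mu'(\Omega)<\infty$. The image of
any compact subset of $M(F)$ lies in such an $\Omega$, so $\Co_M$ is Radon.

The geometric class of $\delta$ is closed and its orbit map is smooth
\cite[9.1, 9.2]{Bo2}. The $G(F)$-orbits in its set of $F$-points are thus open,
and hence closed. Since $M(F)$ has finite index in the centralizer of $\delta$,
the map $G(F)/M(F)\to G(F),\ g\mapsto g\delta g^{-1}$ is proper, and $H_M$ has
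finite index in $H$. Let $\Omega\subset G(F)$ be compact. If
$g\gamma g^{-1}\in\Omega$, then $g\delta g^{-1}$ lies in the compact set of $Q$-th
powers of elements of $\Omega$. Hence $g\in\Omega_1M(F)$ for a fixed compact set
$\Omega_1$. With suitable normalizations,
\[ \mu_\Co(\Omega)=\int_{G(F)/M(F)}\mu_{\Co_M}(g^{-1}\Omega g)\,dg. \]
The integrand vanishes outside the image of $\Omega_1$, and it is bounded by
$\mu_{\Co_M}(\Omega_1^{-1}\Omega\Omega_1)<\infty$.
\end{proof}

\subsection{Smooth centralizers}

\begin{lemma}\label{lem:smooth}
Suppose $\gamma\in G(F)$ has smooth centralizer, and $\gamma_s$ is central.
Suppose also that the values at $\gamma_s$ of the characters of the center are
algebraic over a global subfield $K$. Then the class of $\gamma$ is arithmetic.
\end{lemma}
\begin{proof}
Extend $G$ to a reductive group scheme $\mathcal G$ over a finitely generated
$K$-algebra $R\subset F$. Over $\Spec(R\otimes_KF)$, the scheme of isomorphisms
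between $\mathcal G$ and the constant group $G$ is smooth
\cite[Theorem 7.1.9]{Co}. Hence $\mathcal G_s\cong G$ for all $s\colon R\to F$
near the inclusion. By Lemma \ref{lem:approx}(b), $G$ has a model over $K^h$.

Let $\ol K\subset\ol F$ be the algebraic closure of $K$. By assumption
$\gamma_s\in G(\ol K)$. The unipotent variety over $\ol K$ is a finite union of
orbits \cite{Lu}, so each geometric unipotent class meets $G(\ol K)$. The closure
$V$ of the geometric class of $\gamma$ is therefore defined over $\ol K$. It is
also defined over $F$, being the closure of the image of the orbit map. The
smallest field of definition of its ideal is thus contained in
$\ol K\cap F=K^h$. Since the orbit map $G\to V$ is smooth, the class of $\gamma$
is open in $V(F)$. By Lemma \ref{lem:approx}(b) it meets $V(K^h)$.
\end{proof}

\subsection{Simple groups}

\begin{proposition}\label{prop:simple}
If $G$ is absolutely simple and adjoint, and $p$ is good for $G$, then the class
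of any unipotent element $u\in G(F)$ is arithmetic.
\end{proposition}
\begin{proof}
If $G$ is not of type $A$, then $p$ is very good. In that case all centralizers
are smooth \cite[Theorem 1.2]{BMRT}, and Lemma \ref{lem:smooth} applies.

In type $A$, the group $G$ is the adjoint group of a group $\wt G$ of one of two
kinds \cite[\S26]{KMRT}. Either $\wt G$ is the group of units of a central simple
algebra, with center $\mathbb G_m$. Or it is a group of unitary similitudes for a
separable quadratic extension $E/F$, with center $\on{Res}_{E/F}\mathbb G_m$. Over
$\ol F$ it becomes $\GL_n$ or $\GL_n\times\mathbb G_m$, so its centralizers are
smooth. By Hilbert's Theorem 90, $u$ lifts to $\tilde u\in\wt G(F)$. The
semi-simple part $c$ of $\tilde u$ is central, and $c^Q$ is $F$-rational for some
power $Q$ of $p$. Take $Q$ minimal, and put $z=c^Q$. It suffices to choose the
lift so that Lemma \ref{lem:smooth} applies to it. In the first case any lift
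will do, by Lemma \ref{lem:approx}(a).

In the second case $z\in E^\times$. Let $\tau=\Tr(z)$, and let
$\kappa=\Nm(c)\in F^\times$ be the multiplier of $\tilde u$. The characters of the
center take $c$ to monomials in $z^{1/Q}$ and $\bar z^{1/Q}$, and
\begin{equation}\label{eq:quadratic}
 z^2-\tau z+\kappa^Q=0.
\end{equation}
It is therefore enough to arrange that $\tau$ and $\kappa$ are algebraic over a
common global subfield. Replacing $\tilde u$ by $e\tilde u$, for $e\in E^\times$,
replaces $(\tau,\kappa)$ by $(\Tr(ze^Q),\,\kappa\Nm(e))$. If $Q=1$, take
$e=z^{-1}$. If $z\in F$, take $e=1$ and a global subfield containing $z$.

In the remaining case $p$ divides $Q$, $z\ne\bar z$, and $z\notin E^p$ by
minimality. Differentiating \eqref{eq:quadratic} gives
$(z-\bar z)\,dz=z\,d\tau$, so $d\tau\ne0$. Choose a global subfield containing
$\tau$, with uniformizer $t$, and write
\[ \tau=\alpha(t),\qquad\kappa=\beta(t),\qquad \alpha,\beta\in\Fq((X)). \]
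Then $\alpha$ is algebraic over $\Fq(X)$, and $\alpha'(t)\ne0$. The equation
$\alpha(t')=\Tr(ze^Q)$ defines a uniformizer $t'=t'(e)$ as an analytic function of
$e$ near $1$. We have $t'(1)=t$, and the derivative of $t'$ vanishes since $p$
divides $Q$. Restrict $e$ to a line $1+Fe_0$ with $\Tr(e_0)\ne0$. On this line the
function
\[ e\mapsto\kappa\Nm(e)-\beta(t'(e)) \]
has a simple zero at $e=1$. Let $\beta_n$ be the Laurent polynomial obtained by
truncating $\beta$ in degree $n$. On a small disc, the functions
$(\beta-\beta_n)(t'(e))$ tend to zero uniformly, and so do their Lipschitz
constants. By the contraction principle, for large $n$ there is $e$ with
$\kappa\Nm(e)=\beta_n(t'(e))$. For this $e$, the new values $\alpha(t')$ and
$\beta_n(t')$ of $\tau$ and $\kappa$ are both algebraic over $\Fq(t')$.
\end{proof}

\begin{theorem}[Good characteristic]\label{th:good}
Let $G$ be a connected reductive group over $F$, and suppose $p$ is good for $G$.
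Then every conjugacy class in $G(F)$ is Radon. That is, the orbital integral of
any $f\in C_c(G(F))$ at any element of $G(F)$ converges absolutely.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:descent} it suffices to treat $u\in\ol M(F)$. We have
$\ol M(F)=\prod_iM_i(F_i)$, where the $F_i/F$ are finite separable extensions and
the $M_i$ are absolutely simple adjoint groups. The root system of $M$ is a
subsystem of that of $G$. A system of type $A$ has only subsystems with components
of type $A$, a classical system has only classical subsystems, and $E_8$ lies in no
other irreducible system. Hence $p$ is good for each $M_i$. By Proposition
\ref{prop:simple} and Theorem \ref{th:arith}, the class of each component of $u$ is
Radon, and so is the product of these classes.
\end{proof}

\begin{remark}
Proposition \ref{prop:descent} and Lemma \ref{lem:smooth} hold for all $p$. For
connected groups, they reduce the remaining convergence problem to the
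non-arithmetic unipotent classes of simple adjoint groups in bad characteristic
$p\le5$. Such classes have non-smooth centralizers. They carry invariant measures
by Theorem \ref{th:volume}, but our argument does not decide whether they are
Radon.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABM} A.~Alekseev, H.~Bursztyn, and E.~Meinrenken,
\emph{Pure spinors on Lie groups}, Ast\'erisque \textbf{327} (2009), 131--199.

\bibitem{BMRT} M.~Bate, B.~Martin, G.~R\"ohrle, and R.~Tange,
\emph{Complete reducibility and separability}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 4283--4311.

\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the
group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math.
Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem{Bo1} A.~Borel, \emph{Some finiteness properties of adele groups over
number fields}, Publ. Math. IH\'ES \textbf{16} (1963), 5--30.

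\bibitem{Bo2} A.~Borel, \emph{Linear algebraic groups}, second ed., Springer, 1991.

\bibitem{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of
algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

\bibitem{Co} B.~Conrad, \emph{Reductive group schemes}, Autour des sch\'emas en
groupes I, Panor. Synth\`eses 42/43, Soc. Math. France, 2014.

\bibitem{CGP} B.~Conrad, O.~Gabber, and G.~Prasad, \emph{Pseudo-reductive groups},
second ed., Cambridge Univ. Press, 2015.

\bibitem{DKV} P.~Deligne, D.~Kazhdan, and M.-F. Vign\'eras,
\emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques},
Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984,
33--117.

\bibitem{Gr} M.~J. Greenberg, \emph{Rational points in Henselian discrete
valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

\bibitem{Ha} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber
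Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969), 33--54.

\bibitem{Ho} A.~J. Hoffman, \emph{On approximate solutions of systems of linear
inequalities}, J. Research Nat. Bur. Standards \textbf{49} (1952), 263--265.

\bibitem{KP} W.~Kim and M.~Park, \emph{Convergence of orbital integrals on unitary
groups in positive characteristic}, arXiv:2605.10053.

\bibitem{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol,
\emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{Le} B.~Lemaire, \emph{Une mesure de Radon invariante sur les $F$-strates
unipotentes}, arXiv:2212.07247.

\bibitem{Lu} G.~Lusztig, \emph{On the finiteness of the number of unipotent
classes}, Invent. Math. \textbf{34} (1976), 201--213.

\bibitem{Mc} G.~J. McNinch, \emph{Nilpotent orbits over ground fields of good
characteristic}, Math. Ann. \textbf{329} (2004), 49--85.

\bibitem{RR} R.~Ranga Rao, \emph{Orbital integrals in reductive groups},
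Ann. of Math. \textbf{96} (1972), 505--510.

\bibitem{Ri} R.~W. Richardson, \emph{Affine coset spaces of reductive algebraic
groups}, Bull. London Math. Soc. \textbf{9} (1977), 38--41.

\bibitem{Se} J.-P. Serre, \emph{Sur le nombre des points rationnels d'une courbe
alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{296} (1983), 397--402.

\bibitem{SS} T.~A. Springer and R.~Steinberg, \emph{Conjugacy classes}, Lecture
Notes in Math. 131, Springer, 1970, 167--266.

\bibitem{St} H.~Stichtenoth, \emph{Algebraic function fields and codes}, second
ed., Springer, 2009.

\end{thebibliography}

\end{document}
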